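\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\bo}{\boldsymbol\omega}
\newcommand{\fg}{\mathfrak g}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Expanding curves over function fields]{Equidistribution of expanding
curves over function fields and Dirichlet's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take an analytic curve in $n$-space over $\F_q((T^{-1}))$ which lies in no affine
hyperplane and whose derivative is not identically zero. We prove that its
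expanding translates in the space of lattices equidistribute with a power saving
error term, for all weights and in every characteristic. Consequently
Dirichlet's theorem admits no improvement at almost every point of the curve. In
place of Ratner's theorems the proof uses entropy and the Kakeya estimate over
local fields.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dirichlet's theorem over function fields}
Let $q$ be a power of a prime $p$. Put $R=\F_q[T]$, $K=\F_q((T^{-1}))$,
$\pi=T^{-1}$ and $\OO=\F_q[[\pi]]$. We normalize $|T|=q$, use the sup norm on
vectors and matrices, and give $\OO$ Haar measure one. Fix $n\ge2$ and put
$d=n+1$. For $\bt=(t_1,\dots,t_n)\in\mathbb N^n$ write $t_0=t_1+\dots+t_n$ and
$\lfloor\bt\rfloor=\min_i t_i$. Dirichlet's theorem (DT) over $K$ reads as follows.
\begin{description}
\item[DT] For $x\in K^n$ and $\bt\in\mathbb N^n$ there is a nonzero
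$(Q_0,\dots,Q_n)\in R^d$ with
\[
|Q_0+Q_1x_1+\dots+Q_nx_n|<q^{-t_0},\qquad |Q_i|\le q^{t_i}\quad(1\le i\le n).
\]
\end{description}
Let $\mathcal T\subset\mathbb N^n$ be infinite and $0<\epsilon\le1$. We write
$x\in\DI_\epsilon(\mathcal T)$ if the system
\begin{equation}\label{system}
|Q_0+Q_1x_1+\dots+Q_nx_n|<\epsilon q^{-t_0},\qquad
|Q_i|<\epsilon q^{t_i}\quad(1\le i\le n)
\end{equation}
has a nonzero solution for all but finitely many $\bt\in\mathcal T$. As the
absolute value is discrete, $\epsilon=1$ is already an improvement of DT, and
$\DI_1(\mathcal T)$ is the largest of these sets.

Over $\mathbb R$, improvements of DT on curves were first studied by Davenport and
Schmidt \cite{DS}. Kleinbock and Weiss \cite{KW} excluded improvements by a small
factor for a wide class of measures. The problem for analytic curves was settled
by Shah.

\begin{theorem}[\cite{Sh1,Sh2}]\label{shah}
At almost every point of an analytic curve in $\mathbb R^n$ that lies in no affine
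hyperplane, the real analogue of DT cannot be improved by any factor $\epsilon<1$.
\end{theorem}

Over $K$ the best previous result that we know of is due to Ganguly and Ghosh. It
is the counterpart of \cite{KW} and applies to good nonplanar maps and Federer
measures. For polynomial curves it says the following.

\begin{theorem}[\cite{GG}]\label{gg}
If $\varphi:\OO\to K^n$ is a polynomial curve lying in no affine hyperplane, there
is $\epsilon_0>0$ such that for every $\epsilon<\epsilon_0$ and every infinite
$\mathcal T$ one has $\varphi(s)\notin\DI_\epsilon(\mathcal T)$ for almost all $s$.
\end{theorem}

The proof of Theorem \ref{shah} rests on Ratner's classification of measures
invariant under a one-parameter unipotent group. The classification results
\cite{EG,Mo,MS} in positive characteristic concern semisimple, horospherical and
certain solvable groups, and they do not cover this case.

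\subsection{Nonimprovability of DT on curves and manifolds}
We remove the restriction $\epsilon<\epsilon_0$ when the smallest weight is
unbounded.

\begin{definition}
A map $\varphi=(\varphi_1,\dots,\varphi_n):\OO^l\to K^n$ is \emph{analytic} if it
is given by power series converging on $\OO^l$. It is \emph{nonplanar} if
$1,\varphi_1,\dots,\varphi_n$ are linearly independent over $K$, and
\emph{separable} if its derivative is not identically zero. If $l=1$ we call it a
curve.
\end{definition}

\begin{theorem}\label{dirichlet}
Let $\varphi:\OO^l\to K^n$ be analytic, nonplanar and separable, and suppose that
$\lfloor\bt\rfloor$ is unbounded on $\mathcal T$. Then
$\varphi(s)\notin\DI_1(\mathcal T)$ for almost every $s$.
\end{theorem}

This follows from an equidistribution theorem. Let $G=SL_d(K)$ and
$\Gamma=SL_d(R)$, and let $\mu$ be the invariant probability measure on the space
of lattices $X=G/\Gamma$. Let $G_0=SL_d(\OO)$, and for $j\ge1$ let $G_j$ be the
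kernel of reduction modulo $\pi^j$. A function on $X$ has \emph{level} $j$ if it
is $G_j$-invariant. Put
\[
g_\bt=\diag(T^{t_0},T^{-t_1},\dots,T^{-t_n}),\qquad
u(x)=\begin{pmatrix}1&x\\0&I_n\end{pmatrix}.
\]

\begin{theorem}\label{main}
Let $\varphi$ be an analytic, nonplanar and separable curve. There is $\kappa>0$
such that for all $y\in X$, $\bt\in\mathbb N^n$ and bounded $f$ of level $j$,
\[
\left|\int_\OO f\big(g_\bt u(\varphi(s))y\big)\,ds-\int_Xf\,d\mu\right|
\ll_{\varphi,y} q^{\,j-\kappa\lfloor\bt\rfloor}\|f\|_\infty .
\]
\end{theorem}

For the full horospherical group in place of a curve, see \cite{KL}. The error
term gives more when the weights are equal. Let
$\mathcal T_0=\{(t,\dots,t):t\ge1\}$ and $g_{\mathbf 1}=g_{(1,\dots,1)}$.

\begin{theorem}\label{equal}
Let $\varphi$ be an analytic, nonplanar and separable curve.
\begin{enumerate}
\item The set of $s$ with $\varphi(s)\in\DI_1(\mathcal T_0)$ has Hausdorff
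dimension less than one.
\item For almost every $s$ the sequence $g_{\mathbf 1}^tu(\varphi(s))\Gamma$,
$t\ge1$, is equidistributed with respect to $\mu$. In particular it is unbounded,
so $\varphi(s)$ is not badly approximable.
\end{enumerate}
\end{theorem}

The real counterpart of (2) is due to Solan and Wieser \cite{SW}.

\subsection{Examples}
The theorems apply to $(s,s^2,\dots,s^n)$ for all $n$ and $p$, although its
Wronskian vanishes when $p\le n$. They also apply to $(s,s^p)$, all of whose
tangent lines are parallel.

Separability cannot be omitted from Theorems \ref{dirichlet} and \ref{main}. The
curve $(s^p,s^{2p},\dots,s^{np})$ is nonplanar and has coordinates in
$\F_q((T^{-p}))$. Take $\bt=(t,\dots,t)$ with $p\nmid t$ and $\epsilon=1$, and look
for $Q_i\in\F_q[T^p]$. Then \eqref{system} amounts to $\lfloor nt/p\rfloor$ linear
equations over $\F_q$ in $n\lceil t/p\rceil$ unknowns. Hence it has a nonzero
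solution for every $s$.

\subsection{Method of proof}
As in \cite{Sh1}, a rotation makes the translated curve almost invariant under a
root subgroup $U$. We study $U$-invariant measures through a diagonal element $a$
that expands $U$. The next $m$ steps of an $a$-trajectory are described by a flag
modulo $\pi^m$ together with a coordinate along $U$, and the last $m$ steps have a
similar description. We prove two inequalities between this future and this past.

The group $U$ moves the future flag along a line whose direction is the past flag.
So the Kakeya estimate of Salvatore \cite{Sa}, which builds on work of Arsovski
\cite{Ar}, shows that the past has essentially no more entropy than the future.
(For entropy forms of the Kakeya problem see \cite{GR}.) On the other hand, if the
entropy of the future is not nearly maximal, then past and future share a definite
amount of information. Together these facts lower the entropy per step by a fixed
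amount each time $m$ is doubled, which cannot continue indefinitely. Thus the
entropy is nearly maximal, and equidistribution follows from mixing.

The outline of a closing lemma, growth of dimension and a spectral gap goes back
to Bourgain and Gamburd \cite{BG}. It is the one used for real unipotent flows in
\cite{LMW,Ya,LMY}, and its last step is an argument of Venkatesh \cite{Ve}.
Section \ref{sreg} contains the non-escape estimates and the closing lemma,
Section \ref{sequi} the entropy argument, and Section \ref{sapp} the proofs of the
theorems above.

\section{Preliminaries}
Logarithms are to base $q$, and $\OO_m=\OO/\pi^m\OO$. Implied constants may depend
on $q$, $n$, the curve, and the constants $C,\alpha$ introduced below.

\subsection{Lattices and mixing}
By the Birkhoff decomposition every $y\in X$ can be written as
\begin{equation}\label{birk}
y=kb\Gamma,\qquad k\in G_0,\quad b=\diag(T^{e_1},\dots,T^{e_d}),\quad
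e_1\ge\dots\ge e_d,
\end{equation}
with $b$ unique. The shortest nonzero vector of $y$ has length $q^{e_d}$. Let
$X_E$ be the compact open set on which all $|e_i|\le E$. A lattice outside $X_E$
has a nonzero vector shorter than $q^{-E/n}$. The stabilizer in $G_0$ of a point
of $X_E$ has at most $q^{d^2(2E+1)}$ elements. Moreover
\begin{equation}\label{dani}
\text{\eqref{system} with $\epsilon=1$ has no nonzero solution}
\iff g_\bt u(x)\Gamma\in X_0 .
\end{equation}

We use the decay of matrix coefficients (see \cite{CHH} and \cite[\S2]{AGP}):
there is $\beta\in(0,\frac12]$ such that for $g\in G$ and $f_1,f_2\in L^2(\mu)$ of
level $j$,
\begin{equation}\label{mix}
\left|\int f_1(gy)f_2(y)\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\right|
\le q^{O(j)}\|g\|^{-\beta}\|f_1\|_2\|f_2\|_2 .
\end{equation}

\subsection{Good functions}
A function $h$ on a ball $B\subset K$ is \emph{$(C,\alpha)$-good} if for every
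ball $B'\subset B$ and $\delta>0$ the set $\{s\in B':|h(s)|<\delta\sup_{B'}|h|\}$
has measure at most $C\delta^\alpha|B'|$. This property passes to maxima of
absolute values. Polynomials of degree at most $r$ are $(O_r(1),1/r)$-good
\cite{KT}. In particular they satisfy
\begin{equation}\label{remez}
\sup_B|h|\ll_r(|B|/|S|)^r\sup_S|h|\qquad(S\subset B,\ |S|>0).
\end{equation}
The same holds on $\OO$, with a uniform $r$, for $h$ in a finite dimensional space
of analytic functions. Indeed, by Weierstrass preparation $|h|$ is the absolute
value of a polynomial, whose degree is locally constant on the compact unit sphere
of that space.

For a primitive submodule $\Delta\subset R^r$ let $p_\Delta$ be the wedge product
of a basis. Quantitative nondivergence takes the following form.

\begin{theorem}[{\cite{KT}, see also \cite[\S6]{GG}}]\label{qnd}
Let $h:B\to GL_r(K)$ be continuous. Suppose that for every nonzero primitive
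$\Delta\subset R^r$ the function $\|h(s)p_\Delta\|$ is $(C,\alpha)$-good on $B$ and
has supremum at least $1$. Then the set of $s\in B$ for which $h(s)R^r$ has a
nonzero vector shorter than $\delta$ has measure $\ll_r\delta^\alpha|B|$.
\end{theorem}

\subsection{Entropy and the Kakeya estimate}
We write $H$ for Shannon entropy and $I$ for mutual information. Let $\xi,\zeta$
take finitely many values. Besides the chain rule we need two standard facts.
\begin{itemize}
\item[(E1)] Suppose that the law of $(\xi,\zeta)$ is at most $q^E$ times a
probability law under which $\xi$, given $\zeta$, is uniform on a set of size
$q^r$. Then $H(\xi\mid\zeta)\ge r-E$.
\item[(E2)] For any real function $v$ one has
$\mathbb E\,v(\xi,\zeta)\le I(\xi;\zeta)+\log\mathbb E'q^{v(\xi,\zeta)}$, where
$\mathbb E'$ refers to the product of the marginals.
\end{itemize}
The first holds because $r-H(\xi\mid\zeta)$ is bounded by the relative entropy of
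the two laws. The second is Jensen's inequality.

\begin{theorem}[{\cite[Proposition 6]{Sa}}]\label{kakeya}
Let $\Omega\subset\OO_m^r$ and $\theta>0$. The number of primitive $w\in\OO_m^r$
such that some line $x+\OO_mw$ contains at least $\theta q^m$ points of $\Omega$ is
$\ll_r(m/\theta)^r|\Omega|$.
\end{theorem}

\section{Regular measures and non-escape of mass}\label{sreg}
All representations $W$ of $G$ are algebraic and defined over $\F_q$. A basis over
$\F_q$ determines the norm and the set $W(R)$ of integral vectors. The space $W^G$
of fixed vectors is defined over $\F_q$, so an integral vector outside $W^G$ has
distance at least $1$ from it.

\subsection{Expansion of vectors}
The next lemma is a quantitative form of the linear expansion result in
\cite{Sh2}. We prove it by convexity, which avoids complete reducibility.

\begin{lemma}\label{expand}
Let $\varphi$ be an analytic nonplanar curve. For all $w\in W$ and $\bt$,
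\[
\sup_{s\in\OO}\|g_\bt u(\varphi(s))w\|\gg_W
q^{\lfloor\bt\rfloor/n}\operatorname{dist}(w,W^G).
\]
\end{lemma}

\begin{proof}
Call the supremum $M$, and assume $t_1\ge\dots\ge t_n$. A \emph{weighted basis} is
a basis $\lambda$ of the dual of $K^d$ together with real weights $\theta$ of sum
zero. Decompose $w=\sum w_\chi$ under the torus of $G$ that is diagonal in the
coordinates $\lambda$, and put
$\|w\|_{\lambda,\theta}=\max_\chi q^{\langle\chi,\theta\rangle}\|w_\chi\|$. These
norms have two properties.
\begin{itemize}
\item[(i)] $\log\|w\|_{\lambda,\theta}$ is convex in $\theta$.
\item[(ii)] Replacing a basis element of smallest weight by another functional,
with the same weight, changes the norm by a factor bounded in terms of the two
bases only.
\end{itemize}
For (ii), note that the two tori are conjugate by a product of root elements whose
roots are nonpositive on $\theta$.

Let $x_0,\dots,x_n$ be the coordinate functionals. Choose $s_1,\dots,s_{d+1}$ such
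that, for $0\le r\le n$, any $r+1$ of the functionals $\ell_i=(1,\varphi(s_i))$
form a basis together with $x_{r+1},\dots,x_n$. Almost every choice works, since by
nonplanarity the relevant determinants are nonzero analytic functions. For a set
$\Sigma$ of $r+1$ indices, let $\mathcal B_\Sigma$ be the corresponding basis with
weight $(t_{r+1}+\dots+t_n)/(r+1)$ on each $\ell_i$, $i\in\Sigma$, and weight
$-t_i$ on $x_i$, $i>r$.

We claim that $\|w\|_{\mathcal B_\Sigma}\ll M$. For $\Sigma=\{i\}$ this norm is
comparable to $\|g_\bt u(\varphi(s_i))w\|$. Let $|\Sigma|=r+2\le d$. For each
$i\in\Sigma$ replace $x_{r+1}$ by $\ell_i$ in $\mathcal B_{\Sigma\setminus\{i\}}$.
By (ii) and induction the resulting norm of $w$ is $\ll M$. These $r+2$ weighted
bases have the same underlying basis as $\mathcal B_\Sigma$, and their weights
average to those of $\mathcal B_\Sigma$. So (i) proves the claim.

For $|\Sigma|=d$, the weights just used are the $d$ permutations of
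$t_n(\frac1n,\dots,\frac1n,-1)$. Every nonzero character $\chi$ is at least
$t_n/n$ on one of them. Hence $\|w-w^\Sigma\|\ll q^{-t_n/n}M$, where $w^\Sigma$ is
the component of weight zero for the basis $(\ell_i)_{i\in\Sigma}$. It remains to
show that the linear map $w\mapsto(w-w^\Sigma)_\Sigma$ has kernel $W^G$.

Let $w$ be in the kernel, and let $S$ be the torus of $\ell_1,\dots,\ell_d$. Write
$\ell_{d+1}=\sum c_l\ell_l$, where all $c_l\ne0$. Fix $i\le d$, and let $h\in G$
add $\sum_{l\ne i}(c_l/c_i)\ell_l$ to the coordinate $\ell_i$ and keep the others.
Replacing $\ell_i$ by $\ell_{d+1}$ gives the torus $h^{-1}Sh$. So both $w$ and $hw$
are fixed by $S$. But $hw-w$ is a sum of vectors of nonzero weight, whence $hw=w$.
The $S$-conjugates of $h$ are Zariski dense in the group of transvections that
alter only the coordinate $\ell_i$. These $d$ groups generate $G$.
\end{proof}

\subsection{Regular measures}
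Let $\be$ be the matrix unit in position $(1,d)$, and put
\[
u_\sigma=1+\sigma\be,\qquad U_\ell=\{u_\sigma:|\sigma|\le q^\ell\},\qquad
U=\bigcup_\ell U_\ell,\qquad a=\diag(T,1,\dots,1,T^{-1}).
\]
Then $aU_\ell a^{-1}=U_{\ell+2}$. Let $\fg=\mathfrak{sl}_d(K)$ and let $\rho$ be
the coadjoint representation on $\fg^*$. The group $G$ acts on $\End(\fg^*)$ by
left multiplication through $\rho$. Let $V$ be the quotient of the exterior algebra
$\bigwedge\End(\fg^*)$ by its fixed vectors. Since $G$ is perfect, $V^G=0$. Put
$A=2\dim V+2$.

For an integer $L\ge1$, let $Z_L$ be the set of $g\Gamma\in X$ such that either
$\|gw\|\le q^{-L}$ for some nonzero $w\in R^d$, or
\begin{equation}\label{stay}
\sup_{u\in U_{AL}}\|ugw\|\le q^L\quad\text{for some nonzero }w\in V(R).
\end{equation}

\begin{definition}
A probability measure $\nu$ on $X$ is \emph{$N$-regular}, with constants
$C,\alpha>0$, if it is $U_N$-invariant and $\nu(Z_L)\le Cq^{-\alpha L}$ for
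$1\le L\le N/A$.
\end{definition}

\begin{lemma}\label{escape}
Let $h:B\to G$ be continuous. Suppose that for $W=K^d$ and for $W=V$:
\begin{enumerate}
\item $\|Mh(s)w\|$ is $(C,\alpha)$-good on $B$ for all $M\in GL(W)$ and
$w\in\bigwedge W$;
\item $\sup_B\|h(s)w\|\ge q^N$ for all integral $w\in\bigwedge W$ not fixed by $G$.
\end{enumerate}
Then $|\{s\in B:h(s)\Gamma\in Z_L\}|\ll q^{-\alpha L}|B|$ for $1\le L\le N/A$.
\end{lemma}

\begin{proof}
Short vectors in $h(s)R^d$ are handled directly by Theorem \ref{qnd}. For
\eqref{stay} put $r=\dim V$. Let $V_0$ be the space of $U$-fixed vectors and $V_1$
a complement defined over $\F_q$. Let $M$ act as $\pi^{2L}$ on $V_0$ and as
$T^{2rL}$ on $V_1$.

If \eqref{stay} holds, the nonconstant coefficients of the polynomial
$\sigma\mapsto u_\sigma gw$ are $O(q^{L-AL})$. So is the $V_1$-component of $gw$,
and therefore $\|Mgw\|\ll q^{-L}$. It suffices to check that Theorem \ref{qnd}
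applies to $Mh$. If $p_\Delta$ is not fixed by $G$, then
$\sup_B\|Mh(s)p_\Delta\|\ge q^{N-2rL}\ge1$. If it is fixed, then $K\Delta$ is a
nonzero invariant subspace. It is not contained in $V_0$, because the conjugates
of $U$ generate $G$ and $V^G=0$. Hence $p_\Delta$ has a nonzero integral component
involving $V_1$, and $\|Mp_\Delta\|\ge q^{2rL-2(r-1)L}\ge1$.
\end{proof}

\subsection{A closing lemma}
For $k\in G_0$ put $\be_k=k^{-1}\be k$. We show that for a regular measure this
matrix is rarely close to a given hyperplane.

\begin{lemma}\label{closing}
There is $\kappa_0>0$, depending only on $q,n,\alpha$, with the following
property. Let $\nu$ be $N$-regular, $E\ge1$, $0\le r\le N$, and let
$\lambda\in\fg^*$ have norm one. Then the points of $X_E$ having a representation
\eqref{birk} with $|\lambda(\be_k)|\le q^{-r}$ form a set of $\nu$-measure at most
$q^{O(E)-\kappa_0r}$.
\end{lemma}

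\begin{proof}
There are at most $(2E+1)^d$ choices of $b$, so we fix one. Let
$\widetilde Y=\{kb:k\in G_0,\ |\lambda(\be_k)|\le q^{-r}\}$, let $Y$ be its image
in $X$, and put $D=\dim\End(\fg^*)$. For $g\in G$ define
\[
\mathcal E_\ell(g)=\operatorname{span}_K\{\rho(\gamma):\gamma\in\Gamma,\
U_\ell\,g\gamma\cap\widetilde Y\ne\emptyset\}.
\]
This space increases with $\ell$, and
$\mathcal E_\ell(ug\gamma)=\rho(\gamma)^{-1}\mathcal E_\ell(g)$ for $u\in U_\ell$
and $\gamma\in\Gamma$. In particular its dimension depends only on $g\Gamma$.

Let $g\in\widetilde Y$ and $E\le\ell<r/(6D)$. Then:
\begin{itemize}
\item[(a)] the primitive integral Pl\"ucker vector of $\mathcal E_\ell(g)$ has norm
at most $q^{6D\ell}$;
\item[(b)] $\mathcal E_\ell(g)$ is not stable under left multiplication by
$\rho(G)$.
\end{itemize}
Indeed, the generators $\rho(\gamma)$ are integral and have norm at most
$q^{2\ell+4E}\le q^{6\ell}$, which gives (a). For (b), there is a linear functional
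$\Phi$ on $\End(\fg^*)$ with
\[
\Phi(\rho(h))=\lambda(bh^{-1}g^{-1}\be\,ghb^{-1})\qquad(h\in G).
\]
If $gh\in Ukb$ this equals $\lambda(\be_k)$, so $|\Phi|\le q^{-r}$ on the
generators. The matrices $\be_k$ with $k\in SL_d(\F_q)$ span
$\mathfrak{sl}_d(\F_q)$. Choose such a $k$ with $|\lambda(\be_k)|=1$ and put
$h=g^{-1}kb$. If $\rho(h)$ were in $\mathcal E_\ell(g)$, Cramer's rule would
express it through generators with coefficients at most $q^{6D\ell}$. This would
give $1\le q^{6D\ell-r}$, which is false. Since $1\in\mathcal E_\ell(g)$, (b)
follows.

Let $M$ be an integer to be chosen in terms of $q$ and $n$. Put
$L=\lfloor r/(7DM^D)\rfloor$ and $\ell_i=M^iL$ for $0\le i\le D$. If $L<E$ the
lemma is trivial, so assume $L\ge E$. Then $Y=\bigcup_{i<D}Y_i$, where $Y_i$ is the
set of $g\Gamma\in Y$ with $\mathcal E_{\ell_i}(g)=\mathcal E_{\ell_{i+1}}(g)$.

Suppose that $ug_0\Gamma\in Y_i$ for a proportion at least $q^{-L}$ of the elements
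$u\in U_{\ell_{i+1}}$. Let $w$ be the primitive integral Pl\"ucker vector of
$\mathcal E_{\ell_{i+1}}(g_0)$. For each such $u$ choose $\gamma$ with
$g=ug_0\gamma\in\widetilde Y$. Then $\gamma^{-1}w$ is the Pl\"ucker vector of
$\mathcal E_{\ell_i}(g)$. By (b), $w$ is not fixed by $G$. By (a),
\[
\|ug_0w\|=\|g\gamma^{-1}w\|\le q^{8D\ell_i}.
\]
By \eqref{remez} we get $\|ug_0w\|\le q^{C_1\ell_i}$ on all of $U_{\ell_{i+1}}$,
where the integer $C_1$ depends only on $q$ and $n$. Take $M=AC_1$. The image of
$w$ in $V(R)$ then shows that $g_0\Gamma\in Z_{C_1\ell_i}$. As $\ell_{i+1}\le N$,
averaging over $U_{\ell_{i+1}}$ gives
\[
\nu(Y_i)\le q^{-L}+\nu(Z_{C_1\ell_i})\le q^{-L}+Cq^{-\alpha L}.\qedhere
\]
\end{proof}

\section{Equidistribution of measures on the space of lattices}\label{sequi}

\subsection{Past and future}
For $m\ge2$ put
\[
F_m=G_0\cap a^{-m}G_0a^m,\qquad P_m=G_0\cap a^mG_0a^{-m}.
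\]
Let $F_m'$ and $P_m'$ consist of the elements of $G_0$ that are block lower,
respectively block upper, triangular modulo $\pi^m$, with blocks of sizes
$1,d-2,1$. Inspection of the entries shows that
\begin{equation}\label{cosets}
F_m'=\bigsqcup_{\sigma\in\pi^m\OO/\pi^{2m}\OO}F_mu_\sigma,\qquad
[P_m':P_m]=q^m,
\end{equation}
that $[G_0:F_m']\asymp q^{(2n-1)m}$ and $[G_0:F_m]\asymp q^{2nm}$, and that
\begin{equation}\label{double}
a^mF_{2m}a^{-m}=F_m\cap P_m .
\end{equation}

A random element $k$ of $G_0$ is \emph{$E$-smooth} if its law is at most $q^E$
times a left $U_0$-invariant probability measure, which we call the reference
law. The following two lemmas on the random cosets $F_mk$ and $P_mk$ are proved
in Section \ref{slem}.

\begin{lemma}\label{mono}
If $k$ is $E$-smooth, then $H(P_mk)\le H(F_mk)+O(E+\log m)$.
\end{lemma}

\begin{lemma}\label{gain}
Suppose that $k$ is $E$-smooth and that
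\begin{equation}\label{frost}
\mathbb P\big(|\lambda(\be_k)|\le q^{-r}\big)\le q^{E-\kappa_0r}
\qquad(\lambda\in\fg^*,\ \|\lambda\|=1,\ 0\le r\le m).
\end{equation}
Then for every integer $J\ge1$,
\[
2nm-H(F_mk)\le O\big(J\,(I(F_mk;P_mk)+E+\log m)\big)+d^2\,2^{-J}m .
\]
\end{lemma}

\subsection{Equidistribution of regular measures}

\begin{theorem}\label{regular}
Given $C,\alpha$ there is $\kappa_1>0$ with the following property. If
$a^{-i}\nu$ is $N$-regular for all $0\le i\le N$, then every bounded $f$ of level
$j$ satisfies
\[
\left|\int f\,d\nu-\int f\,d\mu\right|\ll q^{\,j-\kappa_1N}\|f\|_\infty .
\]
\end{theorem}

\begin{proof}
We may assume that $N$ is large.

\smallskip\noindent
\textbf{Step one}: Choice of scales.
Put $\eta=\beta/16$. Take $J$ in Lemma \ref{gain} with $d^22^{-J}\le\eta/2$. We
obtain $c>0$ such that, at any scale $m$ and under the hypotheses of that lemma,
\begin{equation}\label{info}
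H(F_mk)\le(2n-\eta)m\ \Longrightarrow\ I(F_mk;P_mk)\ge3cm-O(E+\log m).
\end{equation}
Now set
\[
i_0=\lceil2n/c\rceil,\qquad m=\lfloor2^{-i_0}N\rfloor,\qquad m_i=2^im,\qquad
E=\lfloor\epsilon m\rfloor,
\]
where $\epsilon>0$ is a sufficiently small constant. Let $X'$ be the set of $y$
with $a^{-m_i}y\in X_E$ for all $0\le i\le i_0$. Regularity gives
$\nu(X\setminus X')\ll q^{-\alpha E/n}$. Put $\nu_0=a^{-m}\nu$ and
\[
\mathcal H=\{y\in X':\nu_0(F_ma^{-m}y)\ge q^{-(2n-2\eta)m}\}.
\]

\smallskip\noindent
\textbf{Step two}: The bound $\nu(\mathcal H)<q^{-E}$.
Suppose it fails, and let $y$ have law $\nu$ conditioned on $\mathcal H$. Write
$y_i=a^{-m_i}y=k_ib_i\Gamma$ as in \eqref{birk}, choosing $k_i$ uniformly among the
finitely many possibilities. Without the conditioning this construction gives a
$U_0$-invariant law, so $k_i$ is $E$-smooth. By Lemma \ref{closing} it satisfies
\eqref{frost} at scale $m_i$, with $O(E)$ in place of $E$. The bounds on the number
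of $b$'s and on stabilizers give
\[
H(Sy_i)=H(Sk_i)+O(E)
\]
for every open subgroup $S\subset G_0$, where $Sy_i$ denotes the orbit.

Let $h_i=H(F_{m_i}y_i)$. The orbit $F_my_0$ takes at most $q^{(2n-2\eta)m}$ values,
so $h_0\le(2n-2\eta)m_0$. Since $y_i=a^{m_i}y_{i+1}$, \eqref{double} and
Lemma \ref{mono} give
\begin{align*}
h_{i+1}&=H(F_{m_i}k_i,P_{m_i}k_i)+O(E)\\
&\le2h_i-I(F_{m_i}k_i;P_{m_i}k_i)+O(E+\log N).
\end{align*}
If $h_i\le(2n-2\eta)m_i$, then \eqref{info} applies to $k_i$. For small $\epsilon$
and large $N$ we conclude that
\[
h_{i+1}/m_{i+1}\le h_i/m_i-c .
\]
By induction $h_{i_0}<0$, which is impossible.

\smallskip\noindent
\textbf{Step three}: Averaging along $U$.
Assume $\int f\,d\mu=0$ and $\|f\|_\infty\le1$. We may also assume $j\le E$, since
otherwise the theorem is trivial for small $\kappa_1$. Let
$\ell=\lfloor m/2\rfloor$ and let $\bar f(y)$ be the average of $f(uy)$ over
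$u\in U_\ell$. By invariance and \eqref{mix},
\begin{equation}\label{small}
\int f\,d\nu=\int\bar f(a^my)\,d\nu_0(y),\qquad
\|\bar f\|_{L^2(\mu)}\le q^{O(E)-\beta m/4}.
\end{equation}
The function $\bar f$ is invariant under $G_{j+m}$, because
$uG_{j+m}u^{-1}\subset G_j$ for $u\in U_\ell$. It is also invariant under the block
upper triangular elements of $G_j$, because they normalize $U_\ell$. The product
of these two groups contains $G_j\cap a^mG_ja^{-m}$. Hence $y\mapsto\bar f(a^my)$
is invariant under
\[
S=G_j\cap a^{-m}G_ja^m,
\]
a subgroup of index $q^{O(j)}$ in $F_m$.

\smallskip\noindent
\textbf{Step four}: Conclusion.
Let $y\in a^{-m}(X'\setminus\mathcal H)$. Then $y\in X_E$, so
$\mu(Sy)\ge q^{-2nm-O(E)}$. By the definition of $\mathcal H$,
\[
\nu_0(Sy)\le q^{2\eta m+O(E)}\mu(Sy).
\]
Summing over these $S$-orbits and using \eqref{small}, we get
\[
\left|\int f\,d\nu\right|\ll q^{-\alpha E/n}+q^{-E}+q^{-\beta m/8+O(E)}.
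\]
For small $\epsilon$ each term is at most $q^{-\kappa_1N}$ with a suitable
$\kappa_1>0$.
\end{proof}

\subsection{Proof of the entropy lemmas}\label{slem}

\begin{proof}[Proof of Lemma \ref{mono}]
By \eqref{cosets} and (E1),
\begin{equation}\label{second}
H(F_mk)\ge H(F_m'k)+m-E,\qquad H(P_mk)\le H(P_m'k)+m .
\end{equation}
So it suffices to compare $F_m'k$ with $P_m'k$. Let $\delta$ be an independent Haar
random diagonal matrix in $GL_d(\OO)$. Denote by $r_i$ the rows of $\delta k$ and
by $c_i$ the columns of $(\delta k)^{-1}$, all reduced modulo $\pi^m$. Put
\[
\xi=(r_1,c_d),\qquad\zeta=(r_d,-c_1)\qquad\text{in }\OO_m^{2d}.
\]
The coset $F_m'k$ is equivalent to the pair of lines $\OO_mr_1,\OO_mc_d$, and
$P_m'k$ to the pair $\OO_mr_d,\OO_mc_1$. In each pair the two generators are
independent and uniform given the lines. Hence
$H(\zeta)-H(\xi)=H(P_m'k)-H(F_m'k)$.

Multiplying $\delta k$ on the left by $u_\sigma$, $\sigma\in\OO$, replaces
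$(\xi,\zeta)$ by $(\xi+\sigma\zeta,\zeta)$. Since $\delta$ normalizes $U_0$, the
reference law of $(\xi,\zeta)$ is invariant under these shears.

Let $p_1,p_2$ be the laws of $\xi,\zeta$, and put $\theta=q^{-E}m^{-2}$. For
$0\le i\le3dm$ let $\Omega_i=\{x:p_1(x)\ge q^{-i}\}$, so that $|\Omega_i|\le q^i$.
Let $\Theta_i$ be the set of $z$ for which there is an $x$ with
$x+\sigma z\in\Omega_i$ for at least $\theta q^m$ values of $\sigma\in\OO_m$. Apply
Theorem \ref{kakeya} to $\OO_m\times\Omega_i$ and the unit multiples of $(1,z)$,
$z\in\Theta_i$. This gives
\[
|\Theta_i|\ll(m/\theta)^{2d+1}q^i .
\]

By shear invariance, the event $\{\xi\in\Omega_i,\ \zeta\notin\Theta_i\}$ has
probability at most $q^E\theta=m^{-2}$. The event
$\{\zeta\in\Theta_i,\ |\Theta_i|\,p_2(\zeta)\le m^{-2}\}$ also has probability at
most $m^{-2}$, and $\xi\notin\Omega_{3dm}$ has probability at most $q^{-dm}$.
Outside the union of all these events, taking $i=\lceil-\log p_1(\xi)\rceil$ gives
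\[
-\log p_2(\zeta)\le-\log p_1(\xi)+O(E+\log m).
\]
The union has probability $w=O(1/m)$. By Jensen's inequality it contributes at most
$w\log(q^{2dm}/w)=O(1)$ to $H(\zeta)$. Thus $H(\zeta)\le H(\xi)+O(E+\log m)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gain}]
Put $D=d^2-1$ and $I=I(F_mk;P_mk)$. Let $h$ be an independent Haar random element
of $F_m'$, and let $g$ be the image of $hk$ in $SL_d(\OO_m)$. Then
$H(g)=H(F_m'k)+\log[F_m':G_m]$, and \eqref{second} gives
\begin{equation}\label{lift}
2nm-H(F_mk)\le Dm-H(g)+E+O(1).
\end{equation}
The line $\omega=\OO_m\be_k\subset\mathfrak{sl}_d(\OO_m)$ is determined by $P_mk$,
so $I(g;\omega)\le I$. We have $u_\sigma k=k(1+\sigma\be_k)$ and
$\be_{u_\sigma k}=\be_k$. Hence under the reference law, and given $\omega$, the law
of $g$ is right invariant under the group $1+\omega$.

Let $\bo=(\omega_1,\dots,\omega_D)$ consist of copies of $\omega$ that are
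conditionally independent given $g$. Then
\begin{equation}\label{copies}
I\big(g,\omega_i;(\omega_l)_{l\ne i}\big)\le DI,\qquad
I(\omega_i;\omega_1,\dots,\omega_{i-1})\le I .
\end{equation}
As a function of $\omega_1,\dots,\omega_{i-1}$, choose $\lambda_i\in\fg^*$ of norm
one that vanishes on these lines modulo $\pi^m$. This is possible since $i-1<D$.
Let $v_i\le m$ be the largest integer such that $\lambda_i$ vanishes on $\omega_i$
modulo $\pi^{v_i}$. By (E2), \eqref{frost} and \eqref{copies},
\begin{equation}\label{angle}
\kappa_0\,\mathbb Ev_i\le I+E+\log(m+1).
\end{equation}

Fix $1\le j\le j'\le\min(2j,m)$, and let $g'$ be $g$ modulo $\pi^{j'}$. The group
$G_j/G_{j'}$ is isomorphic to $\mathfrak{sl}_d(\OO_{j'-j})$. In it consider the
subgroups $S_i=1+\pi^j\omega_i$ and $M_i=S_1\cdots S_i$, with $M_0$ trivial. We have
$|S_i|=q^{j'-j}$, and applying $\lambda_i$ shows that
$|M_{i-1}\cap S_i|\le q^{v_i}$. By (E1), $H(g'\mid g'S_i,\omega_i)\ge j'-j-E$. So
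\eqref{copies} gives
\[
H(g'\mid g'S_i,\bo)\ge j'-j-E-DI .
\]
Given $\bo$, the coset $g'S_i$ determines $g'M_i$. Together with $g'M_{i-1}$ it
leaves at most $q^{v_i}$ possibilities for $g'$. Therefore
\begin{align*}
H(g'\mid g\bmod\pi^j)&\ge H(g'\mid g'M_D,\bo)
=\sum_{i=1}^DH(g'M_{i-1}\mid g'M_i,\bo)\\
&\ge\sum_{i=1}^D\big(H(g'\mid g'S_i,\bo)-\mathbb Ev_i\big)\\
&\ge D(j'-j)-O(I+E+\log m),
\end{align*}
where we used \eqref{angle}. Sum this over $j=\lceil2^{-l}m\rceil$,
$j'=\lceil2^{1-l}m\rceil$, $1\le l\le J$. We obtain
$H(g)\ge D(m-\lceil2^{-J}m\rceil)-O(J(I+E+\log m))$, and \eqref{lift} finishes the
proof.
\end{proof}

\section{Applications}\label{sapp}

\subsection{Expanding curves}

\begin{proof}[Proof of Theorem \ref{main}]
Write $y=g_0\Gamma$, $y_\bt(s)=g_\bt u(\varphi(s))y$ and
$\tau=\lfloor\bt\rfloor$. Let $N=\lfloor c_1\tau\rfloor$, where $c_1>0$ is small in
terms of $\varphi$. We may assume that $N$ is large and $j\le N$.

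For each $i$ with $\varphi_i'\not\equiv0$, discard the $s$ with
$|\varphi_i'(s)|\le q^{-N}$. As these functions are good, the discarded set has
measure exponentially small in $N$. As they are Lipschitz, the rest of $\OO$ is a
union of balls $B$ of radius $q^{-3N}$, on each of which every $\varphi_i'$ varies
only by factors in $1+\pi^N\OO$. It is enough to estimate the average over one
such $B$.

Let $v(s)=(T^{t_0+t_i}\varphi_i'(s))_{1\le i\le n}$, and let $v_l$ be a coordinate
of largest absolute value on $B$. Then $|v_l|$ is constant on $B$, and
separability gives
\begin{equation}\label{speed}
|v_l|\ge q^{t_0+\tau-N}.
\end{equation}
Let $z(s)=\diag(1,z_0(s))\in G_0$, where the last row of $z_0(s)$ is $v(s)/v_l(s)$
and the other rows are, up to sign, the standard basis vectors of index different
from $l$. Fix $s_0\in B$. For $s\in B$ we have
\begin{equation}\label{rotate}
z(s)^{-1}u_\sigma z(s)=u\big(\sigma v(s)/v_l(s)\big),\qquad
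z(s_0)^{-1}z(s)\in G_N .
\end{equation}
Let $\nu$ be the law of $u_\sigma z(s)y_\bt(s)$, with $s\in B$ and
$u_\sigma\in U_{3N}$ independent and uniform.

We claim that $a^{-i}\nu$ is $N$-regular for $0\le i\le N$, with constants
depending only on $\varphi$. It is invariant under $U_{3N-2i}\supset U_N$. Fix
$\sigma$ and consider $h(s)=a^{-i}u_\sigma z(s)g_\bt u(\varphi(s))g_0$. The
coordinates of the vectors $Mh(s)w$ in Lemma \ref{escape} are polynomials of
bounded degree in the functions $\varphi_r$ and $\varphi_r'/\varphi_l'$. After
multiplication by a fixed power of $\varphi_l'$, whose absolute value is constant
on $B$, they lie in a fixed finite dimensional space of analytic functions. This
gives hypothesis (1) of that lemma. If $w$ is integral and not fixed by $G$, then
\eqref{remez} and Lemma \ref{expand} give
\[
\sup_B\|h(s)w\|\ge q^{-O(N)}\sup_\OO\|g_\bt u(\varphi(s))g_0w\|
\gg_yq^{\tau/n-O(N)}.
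\]
This gives hypothesis (2) if $c_1$ is small and $N$ is large. Applying Lemma
\ref{escape} and averaging over $\sigma$ proves the claim.

Put $\delta=\sigma/v_l(s)$. By \eqref{speed}, $|\delta|\le q^{4N-t_0-\tau}\le q^{-3N}$.
Given $s$, the variable $\delta$ is uniform in a ball that does not depend on $s$.
Hence $s+\delta$ is uniform in $B$. By Taylor expansion,
\[
y_\bt(s+\delta)=u(\delta v(s)+x)\,y_\bt(s),\qquad
\|x\|\ll q^{2t_0}|\delta|^2\le q^{8N-2\tau},
\]
so $u(x)\in G_N$. The function $f_B(y')=f(z(s_0)^{-1}y')$ has level $j$ and the
same integral as $f$. By \eqref{rotate},
$f_B(u_\sigma z(s)y_\bt(s))=f(y_\bt(s+\delta))$. Thus
\[
\frac1{|B|}\int_Bf(y_\bt(s))\,ds=\int f_B\,d\nu ,
\]
and Theorem \ref{regular} completes the proof.
\end{proof}

\subsection{Nonimprovability}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
Suppose first that $l=1$. We argue as in \cite{KW}. Choose a sequence in
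$\mathcal T$ along which $\lfloor\bt\rfloor\to\infty$. The restriction of $\varphi$
to any ball is again nonplanar and separable. By Theorem \ref{main}, the functions
$1_{X_0}(g_\bt u(\varphi(s))\Gamma)$ therefore converge weakly in $L^2(\OO)$ to the
constant $\mu(X_0)>0$. So a set on which they all vanish from some index on is
null. Now use \eqref{dani}.

For $l>1$ we use the fibering method of Sprind\v zuk. Assume
$\partial_1\varphi\not\equiv0$, and for $x\in\OO^l$ put
\[
\varphi^x(s)=\varphi\big(x+(s,s^D,\dots,s^{D^{l-1}})\big).
\]
Order monomials lexicographically, comparing the last variable first. Choose a
basis of the span of $1,\varphi_1,\dots,\varphi_n$ with distinct least monomials,
and take $D\ge2$ larger than all exponents in these monomials. Along the curve with
$x=0$ the basis elements then vanish to distinct orders, so $\varphi^0$ is
nonplanar. This is witnessed by a minor of Taylor coefficients, which is an
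analytic function of $x$. Hence $\varphi^x$ is nonplanar for almost every $x$. It
is separable for almost every $x$, since $(\varphi^x)'(0)=\partial_1\varphi(x)$.
The case $l=1$ and Fubini's theorem give the result.
\end{proof}

\subsection{Equal weights}

\begin{proof}[Proof of Theorem \ref{equal}]
Write $g=g_{\mathbf 1}$ and $y_t(s)=g^tu(\varphi(s))\Gamma$, and assume
$\kappa\le1$ in Theorem \ref{main}. If $f$ has level $j$, then $f\circ g^i$ has
level $j+di$.

(1) Let $\chi$ be the indicator function of $X\setminus X_0$, and let $\Pi$ denote
averaging over $G_1$. By \eqref{mix} we can fix $r$ so large that the operator
$\mathcal Lf=\chi\cdot\Pi(f\circ g^r)$ has norm less than one on the functions of
level $1$ in $L^2(\mu)$. Put $\Phi_J=\prod_{i=0}^J\chi\circ g^{ir}$.

We have $G_1=G_1^-G_1^+$, where $G_1^+=u(\pi\OO^n)$ and $G_1^-$ consists of the
elements whose first row vanishes off the diagonal. Conjugation by $g$ maps
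$G_1^-$ into itself and $G_1^+$ onto a larger group. Hence $\Phi_J$ is
$G_1^-$-invariant, and on such functions $\Pi$ is averaging over $G_1^+$. It follows
that $\Pi\Phi_J=\mathcal L\,\Pi\Phi_{J-1}$. So $\int\Phi_J\,d\mu$ decays
exponentially in $J$.

Take $J=\lfloor\kappa t/(2dr)\rfloor$. By Theorem \ref{main}, the set
$\{s:\Phi_J(y_t(s))=1\}$ has measure $\ll q^{-c_2t}$ for some $c_2>0$. It is a union
of balls of radius comparable to $q^{-2dt}$. Thus for each $t'$ the set of $s$ with
$y_t(s)\notin X_0$ for all $t\ge t'$ has dimension at most $1-c_2/(2d)$. By
\eqref{dani} this proves (1).

(2) Let $f$ be locally constant with compact support, and let
$0<\delta<\kappa/(2d)$. Put $\ell=\lceil\delta t\rceil$ and
\[
\Psi_t=\Big|\frac1\ell\sum_{i<\ell}f\circ g^i-\int f\,d\mu\Big|^2 .
\]
By \eqref{mix} and Theorem \ref{main},
$\int_\OO\Psi_t(y_t(s))\,ds\ll_{f,\delta}1/t$. This is summable along the sequence
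obtained by iterating $t\mapsto t+\lceil\delta t\rceil$. So for almost every $s$ the
averages of $f(y_t(s))$ over the corresponding blocks converge to $\int f\,d\mu$.
The full averages then have all their limit points within $2\delta\|f\|_\infty$ of
$\int f\,d\mu$. Let $\delta\to0$ along a sequence, and let $f$ run through the
indicator functions of the countably many compact open sets.
\end{proof}

\end{document}
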